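\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{{\bf E}\,}
\newcommand{\Var}{{\rm Var}\,}
\newcommand{\per}{{\rm per}}
\newcommand{\df}{\stackrel{\rm def}{=}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\T}{{\mathcal T}}

\begin{document}
\title{The optimal rate in the planar Aizenman--Wehr theorem and a rate in the Central Limit Theorem for the travelling salesman}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(S,\kappa)$ be a probability space. A configuration is a map $\omega:{\bf Z}^2\to S$, and its values are called spins. For a finite set $\Lambda\subset{\bf Z}^2$, write $|\Lambda|$ for its cardinality and $\partial\Lambda$ for its outer vertex boundary. Let $H_\Lambda(\omega)$ be bounded measurable functions such that
\begin{equation}\label{h1}
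H_\Lambda-H_{\Lambda'}\mbox{ does not depend on the spins in }\Lambda',\quad\mbox{for }\Lambda'\subset\Lambda,
\end{equation}
and
\begin{equation}\label{h2}
|H_\Lambda(\omega)-H_\Lambda(\omega')|\le C_H|\partial\Lambda|,\quad\mbox{if }\omega=\omega'\mbox{ on }\Lambda .
\end{equation}
Let $f_v(\omega)\in{\bf R}^m$, $v\in{\bf Z}^2$, be measurable functions with $|f_v|\le1$, where $f_v$ depends only on the spins in $v+[-R,R]^2$. Let $\eta_v$ be independent standard normal vectors in ${\bf R}^m$, and let $\beta,\lambda>0$. Denote by $\langle\cdot\rangle_\Lambda^\tau$ the average over configurations equal to $\tau$ outside $\Lambda$, with density proportional to
\[
\exp\Big\{\beta\Big(\lambda\sum_{v\in\Lambda}\eta_v\cdot f_v(\omega)-H_\Lambda(\omega)\Big)\Big\}
\]
with respect to $\kappa^\Lambda$. Given non-random unit vectors $w_v\in{\bf R}^m$, put
\[
M_L^\tau\df\frac1{|\Lambda_L|}\sum_{v\in\Lambda_L}w_v\cdot\langle f_v\rangle^\tau_{\Lambda_L},\qquad \Lambda_L=\{-L,\dots,L\}^2 .
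\]
This is the setting of Dario, Harel and Peled \cite{dhp}, with their consistency condition written in the pointwise form (\ref{h1}). It contains the random-field Ising, Potts and $O(n)$ models and the Edwards--Anderson spin glass.

Imry and Ma \cite{im} predicted that an arbitrarily weak random field destroys long-range order in the plane. Aizenman and Wehr \cite{aw} proved, for a general class of systems, that the spatial average of the observable coupled to the field is asymptotically independent of the boundary condition. Their theorem gives no rate. The best general estimate known to us is the following.

\begin{theorem}[Dario, Harel and Peled \cite{dhp}, Theorem 1]\label{t1}
Let $w_v\equiv w$. There are $C,c>0$, depending only on $\lambda,C_H,m,R$, such that, for $L\ge3$,
\[
{\bf P}\Big\{\sup_{\tau,\tau'}|M_L^\tau-M_L^{\tau'}|>C(\log\log L)^{-1/4}\Big\}\le e^{-cL}.
\]
\end{theorem}

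Much more is known for the random-field Ising model. Its boundary influence decays exponentially \cite{dx,ahp}, and Ding and Wirth \cite{dw} showed that the decay sets in no later than at the scale $\exp\{C\lambda^{-4/3}\}$. These proofs use monotonicity, which general systems lack. Our first result determines the correct rate in Theorem \ref{t1}.

\begin{theorem}\label{t2}
There is a constant $C$, depending only on $m$ and $R$, with the following property. For every $L\ge3$ there is a non-random number $\alpha_L$ such that
\begin{equation}\label{main}
{\bf P}\Big\{\sup_\tau|M_L^\tau-\alpha_L|>\frac{C\,(1+C_H/\lambda)}{(\log L)^{3/4}}\Big\}\le e^{-L}.
\end{equation}
If the families $H_\Lambda$ and $f_v$ are translation invariant and $w_v\equiv w$, then $\alpha_L=\alpha$ may be chosen independent of $L$.
\end{theorem}

\noindent{\it Example} 1. In the random-field Potts model, $S=\{1,\dots,q\}$, the function $-H_\Lambda$ counts the edges meeting $\Lambda$ whose two spins agree, and $f_v=({\bf 1}\{\omega_v=j\})_{j\le q}$. If $w$ is a coordinate vector, then $\alpha=1/q$ by symmetry. Let $\varepsilon,\lambda\le1$ and $L\ge\exp\{C_q(\varepsilon\lambda)^{-4/3}\}$. Then, at any temperature and with probability at least $1-qe^{-L}$, every colour has mean density within $\varepsilon$ of $1/q$ under all boundary conditions. Thus, for spatial averages, the upper bound of Ding and Wirth extends to the Potts model.\medskip

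\noindent{\it Example} 2. The rate in (\ref{main}) cannot be improved. Take the ferromagnetic Ising model at a fixed temperature below the critical one, with $\lambda=w=1$ and $f_v=\varepsilon\omega_v$. Ding, Huang and Xia \cite{dhx} (see also \cite{dw,dz}) proved that, for small $\varepsilon$ and $L\le\exp\{c\varepsilon^{-4/3}\}$, the quantity $\E(\langle\omega_0\rangle^+_{\Lambda_L}-\langle\omega_0\rangle^-_{\Lambda_L})$ is at least half of its value in zero field. In particular, it is bounded away from zero. Choose $\varepsilon=(c/\log 2L)^{3/4}$. Since $\Lambda_L\subset v+\Lambda_{2L}$ for $v\in\Lambda_L$, monotonicity in the domain gives
\[
\E(M_L^+-M_L^-)\ge c'(\log L)^{-3/4}.
\]
Hence no bound whose constants depend only on $\lambda,C_H,m,R$ can have a better order than (\ref{main}). An individual system may of course have faster decay.\medskip

The second result concerns a problem in which the influence of the boundary is the obstacle to normal approximation. For a finite set $\X\subset{\bf R}^2$, let $T(\X)$ be the length of the shortest closed polygon through $\X$, with $T(\X)=0$ if $|\X|\le1$. Let $T_n$ be the value of $T$ on $n$ independent uniform points of the unit square. Beardwood, Halton and Hammersley \cite{bhh} proved that $T_n/\sqrt n$ converges to a constant, and Steele \cite{st} showed that $\Var T_n$ is bounded. Asymptotic normality was a long-standing question, see Chatterjee \cite[Section 5]{ch}. It was recently established by Su \cite{su}, who also treats minimal matching, the Held--Karp bound and some non-uniform samples.

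\begin{theorem}[Su \cite{su}, see Corollary 1.1]\label{t3}
The variables $T_n-\E T_n$ have a non-degenerate normal limit as $n\to\infty$ through even values.
\end{theorem}

We know of no earlier estimate of the rate of this convergence.

\begin{theorem}\label{t4}
There are absolute constants $\sigma$ and $C$ such that, for every $n\ge16$, one can construct $T_n$ and a standard normal variable $Z$ on one probability space so that
\[
\E|T_n-\E T_n-\sigma Z|+\big|\sqrt{\Var T_n}-\sigma\big|\le C\,\varepsilon(n),\qquad
\varepsilon(x)\df\frac{(\log\log x)^2}{(\log x)^{1/4}} .
\]
\end{theorem}

Theorem \ref{t3} shows that $\sigma>0$, but it is not used in the proof of Theorem \ref{t4}. We do not claim that the rate $\varepsilon(n)$ is optimal.

For Theorem \ref{t4} we follow in outline the scheme by which Zaitsev \cite{z}, building on Beirlant and Mason \cite{bm}, estimated the rate in the CLT for the $L_1$-norm of kernel density estimators. The statistic is replaced by a sum over blocks, and exceptional sets are estimated separately. The blocks are made independent by Poissonization, and the effect of the Poisson count is then removed. Theorem \ref{t4} uses all of these steps. The proof of Theorem \ref{t2} has loose analogues of the first two; its disorder is already independent. In \cite{z} distant blocks do not interact, because the kernel has compact support. Here they do, and the trivial bound for the interaction has the same order as the fluctuations.

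Section 2 contains the tool which bounds this interaction. It is based on a multiscale polygon of the kind introduced by Leighton and Shor \cite{ls} and applied to the Ising model in \cite{dw}; the exponent $3/4$ comes from there. In those papers the polygon is fitted to the disorder. We draw the polygon independently and fit the disorder to it, without changing the law of the disorder (Lemma \ref{l2}). This removes the need for monotonicity. Section 3 applies the lemma to spin systems. Section 4 reduces $T_n$ to a sum of independent variables. The idea of comparing boundary conditions is due to \cite{aw}, and it was first applied to tours in \cite{su}. Theorems \ref{t2} and \ref{t4} are proved in Section 5.

The letters $C,c$ stand for positive constants that may change from line to line. They may depend on $m$ and $R$ when we discuss spin systems, and are absolute otherwise.

\section{Preliminary lemmas}

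Fix an integer $k\ge1$ and put $L=8^{8k}$, $N=4k$. Let $\theta$ be the power of $2$ with $\frac14N^{-1/2}<\theta\le\frac12N^{-1/2}$. Regard $Q=\{0,\dots,L-1\}^2$ as a torus, and let $\per(E)$ be the number of its edges with exactly one end in $E$. For $0\le j<N$, set
\[
L_j=8^{-j}L\ge8\sqrt L,\qquad h_j=\theta L_j/8 .
\]
Both are integers. Partition $[0,L)$ into half-open intervals of length $L_j$, called the intervals of level $j$. Attach independent standard normal variables $\zeta_I$ to the intervals $I$ of all levels, and define functions on $[0,L]$ by
\[
\gamma_0\equiv L/2,\qquad
\gamma_{j+1}(x)=\gamma_j(x)+\theta\sum_{I\text{ of level }j}{\rm sign}(\zeta_I)\,{\rm dist}(x,{\bf R}\setminus I).
\]
For $I$ of level $j$, let $I^*$ be its half-open middle half. Put
\[
A=\{(x,y)\in Q:y\le\gamma_N(x)\},
\]
\[
D_I=\{(x,y)\in Q:x\in I^*,\ -h_j\le y-\gamma_j(x)<h_j\}.
\]
Finally, translate all these sets by one independent uniform element of the torus, keeping the same notation. Let ${\mathcal A}$ be the $\sigma$-field generated by the translation and the signs of the $\zeta_I$.

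\begin{lemma}\label{l1}
The sets $D_I$ are disjoint, and $|D_I|=L_jh_j\ge LN^{-1/2}$ for $I$ of level $j$. The set $D_I$ lies in $A$ if $\zeta_I>0$, and in $Q\setminus A$ if $\zeta_I<0$. Moreover,
\begin{equation}\label{per}
\per(A)\le4L,\qquad \per(D_I)\le CN^{3/2}L^{-1/2}|D_I|,
\end{equation}
\begin{equation}\label{gam}
\Gamma\df\sum_I|D_I|^{1/2}=LN\sqrt{\theta/8}\ge\tfrac16LN^{3/4},\qquad \sum_I|D_I|^{1/4}\le CL .
\end{equation}
\end{lemma}

\noindent{\it Proof.} We may ignore the translation. We have $|\gamma_j-L/2|\le2L/7$ and $h_j\le L/16$. So $D_I$ consists of $L_j/2$ columns with $2h_j$ sites each. If $I$ has level $j$, $x\in I^*$ and $i>j$, then
\[
{\rm sign}(\zeta_I)\,(\gamma_i(x)-\gamma_j(x))\ge\theta L_j\Big(\frac14-\frac1{14}\Big)>h_j+\frac{h_j}8 .
\]
This proves the disjointness and the assertion about $A$.

The derivatives of the functions ${\rm dist}(x,{\bf R}\setminus I)$ are distinct Haar functions, and hence are orthogonal. Therefore $\int_0^L|\gamma_N'|\le L\theta\sqrt N\le L$. The set $A$ has $2L$ vertical boundary edges and at most $L+\int|\gamma_N'|$ horizontal ones. Since $|\gamma_j'|\le\theta N$, the same count gives $\per(D_I)\le3NL_j$. This proves (\ref{per}). Relations (\ref{gam}) hold because there are $L/L_j$ intervals of level $j$.\medskip

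Let $\xi$ be a standard normal vector in ${\bf R}^Q$, independent of the construction above, and write $(\cdot,\cdot)$ for the scalar product in ${\bf R}^Q$. The vectors $\varphi_I=|D_I|^{-1/2}{\bf 1}_{D_I}$ are orthonormal. Let $P$ be the orthogonal projection on their span. For $0<\delta\le1$, put $\delta'=1-\sqrt{1-\delta^2}\le\delta^2$ and
\[
\Delta^\pm\df\pm\,\delta\sum_I\zeta_I\varphi_I-\delta'P\xi .
\]
The vectors $\Delta^\pm$ vanish outside $\bigcup D_I$. Given ${\mathcal A}$, each of $|\zeta_I|$ and $|(\xi,\varphi_I)|$ is distributed as the modulus of a standard normal variable. Hence
\begin{equation}\label{mom}
\big(\E(|\Delta_v^\pm|^5\mid{\mathcal A})\big)^{1/5}\le C|D_I|^{-1/2},\quad\mbox{for }v\in D_I .
\end{equation}

\begin{lemma}\label{l2}
Each of the vectors $\xi+\Delta^+$ and $\xi+\Delta^-$ is standard normal. Further, let $g^1,g^2$ be random elements of $[-1,1]^Q$ such that $(\xi,g^1,g^2)$ is independent of the $\zeta_I$ and the translation. Set
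\[
g^+=g^1{\bf 1}_A+g^2{\bf 1}_{Q\setminus A},\qquad g^-=g^2{\bf 1}_A+g^1{\bf 1}_{Q\setminus A},
\]
and assume that, for some $K\ge0$,
\begin{equation}\label{J}
J\df\E\big[(g^+,\Delta^+)+(g^-,\Delta^-)\big]\le KL .
\end{equation}
Then
\begin{equation}\label{key}
\frac1{L^2}\,\E\sum_{v\in Q}(g_v^1-g_v^2)\le\frac{8K}{\delta N^{3/4}}+3\delta\min\{\vartheta,\,3N^{-1/2}\}.
\end{equation}
Here $\vartheta^2$ is the maximum of $\Var(|D|^{-1}\sum_{v\in D}g_v^i)$ over $i=1,2$ and over all possible values $D$ of the sets $D_I$.
\end{lemma}

\noindent{\it Proof.} Let $t\in{\bf R}^Q$ and $t_I=(t,\varphi_I)$. Since $({\rm Id}-\delta'P)^2={\rm Id}-\delta^2P$, integration over $\xi$ gives
\[
\E e^{i(t,\xi+\Delta^\pm)}=e^{-|t|^2/2}\,\E\prod_I\exp\{\pm i\delta t_I\zeta_I+\delta^2t_I^2/2\}.
\]
The number $t_I$ is determined by the translation and by the variables $\zeta_{I'}$ of smaller levels. Integrating level by level, starting from the last one, we see that the product has mean $1$. This proves the first assertion.

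By Lemma \ref{l1}, $g^+-g^-={\rm sign}(\zeta_I)(g^1-g^2)$ on $D_I$. The average of $\varphi_I(v)$ over the translation is $|D_I|^{1/2}/L^2$. Also, $g^++g^-=g^1+g^2$. Consequently,
\begin{equation}\label{id}
J=\delta\sqrt{2/\pi}\;\frac{\Gamma}{L^2}\,\E\sum_v(g^1_v-g^2_v)-\delta'\,\E(g^1+g^2,P\xi).
\end{equation}
Let $g$ be $g^1$ or $g^2$. Given ${\mathcal A}$, the variable $(\xi,\varphi_I)$ is standard normal, and $(g,\varphi_I)$ has variance at most $\vartheta^2|D_I|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{lo1}
\E(g,P\xi)=\sum_I\E(g,\varphi_I)(\xi,\varphi_I)\le\vartheta\,\Gamma .
\end{equation}

For a second bound, let $\overline P=\E P$, and let $(D'_{I'})$ be an independent copy of the family $(D_I)$. The Hilbert--Schmidt norm of $\overline P$ satisfies
\[
\|\overline P\|_{HS}^2=\E\sum_{I,I'}\frac{|D_I\cap D'_{I'}|^2}{|D_I|\,|D'_{I'}|}
\le\E\sum_{I,I'}\frac{|D_I\cap D'_{I'}|}{\max\{|D_I|,|D'_{I'}|\}} .
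\]
The sets of level $j$ cover $Lh_j$ sites. Their union therefore meets the union of the primed sets of level $i$ in $h_jh_i$ sites on average. Thus $\|\overline P\|_{HS}^2\le2\sum_{j\le i}h_i/L_j\le\theta N$. By independence,
\begin{equation}\label{lo2}
\E(g,P\xi)=\E(g,\overline P\xi)\le L\sqrt{\theta N}=\Gamma\sqrt{8/N}.
\end{equation}
Now (\ref{key}) follows from (\ref{gam}), (\ref{J}) and (\ref{id})--(\ref{lo2}).\medskip

The last lemma of this section is the usual patching argument for tours. For families of curves, $|\cdot|$ denotes the total length.

\begin{lemma}\label{l3}
Let ${\mathcal C}$ be a connected finite union of segments in a closed square $B$ of side $\ell$. Let $\T$ consist of finitely many polygonal paths with both ends on ${\mathcal C}$ and at most two closed polygons in $B$. If every point of $\X$ lies on a member of $\T$, then
\[
T(\X)\le|\T|+2|{\mathcal C}|+6\ell .
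\]
\end{lemma}

\noindent{\it Proof.} Regard ${\mathcal C}$ as a graph and each path as one additional edge. Pair the vertices of odd degree and join each pair inside ${\mathcal C}$. Duplicate the edges used an odd number of times in these connections. The resulting graph is connected and has even degrees, so it has an Euler circuit. Attach each closed polygon by a doubled segment of length at most $\sqrt2\,\ell$, and apply the triangle inequality.

\section{Bound for the boundary influence in a block}

For a lattice square $Q$, let $Q^\circ$ be the set of $v$ such that all sites of $v+[-R,R]^2$ lie in $Q$. Put
\[
{\mathcal E}_Q(\omega,\eta)=\lambda\sum_{v\in Q}\eta_v\cdot f_v(\omega)-H_{Q^\circ}(\omega).
\]
Let $[\,\cdot\,]_Q^\tau$ be the average over configurations equal to $\tau$ outside $Q^\circ$, with density proportional to $e^{\beta{\mathcal E}_Q}$. Define
\[
U_Q^+=\sup_\tau\sum_{v\in Q}w_v\cdot[f_v]^\tau_Q,\qquad U_Q^-=\inf_\tau\sum_{v\in Q}w_v\cdot[f_v]^\tau_Q .
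\]
These variables depend only on $(\eta_v)_{v\in Q}$ and satisfy $|U_Q^\pm|\le|Q|$. The sums are Lipschitz in $\eta$, uniformly in $\tau$, so $U_Q^\pm$ are continuous.

Let $B\subset Q$ be a square. Every $f_v$ that depends on a spin in $B^\circ$ has $v\in B$. By (\ref{h1}), conditioning either $[\,\cdot\,]_Q^\tau$ or $\langle\cdot\rangle_Q^\tau$ on the spins $\omega$ outside $B^\circ$ therefore gives $[\,\cdot\,]_B^\omega$. Hence
\begin{equation}\label{dlr}
\sum_{v\in B}w_v\cdot[f_v]_Q^\tau\quad\mbox{and}\quad\sum_{v\in B}w_v\cdot\langle f_v\rangle_Q^\tau\quad\mbox{belong to }[U_B^-,U_B^+].
\end{equation}
In particular, $U^+$ is subadditive and $U^-$ is superadditive under partitions into squares. Set
\[
a_k\df\sup_Q|Q|^{-1}\,\E(U_Q^+-U_Q^-),
\]
where the supremum is over squares of side $8^k$. Then $a_{k+1}\le a_k\le2$.

\begin{lemma}\label{l4}
For all $k\ge1$, we have $a_k\le C\,(1+C_H/\lambda)\,k^{-3/4}$.
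\end{lemma}

\noindent{\it Proof.} Let $Q$ have side $L=8^{8k}$, and identify it with the square of Section 2. Choose boundary conditions $\tau_1(\eta),\tau_2(\eta)$, constant on the cells of a sufficiently fine countable partition of $({\bf R}^m)^Q$, such that the variables $g_v^i=w_v\cdot[f_v]_Q^{\tau_i}$ satisfy
\begin{equation}\label{sel}
\sum_{v\in Q}g_v^1\ge U_Q^+-1,\qquad\sum_{v\in Q}g_v^2\le U_Q^-+1 .
\end{equation}
We shall apply Lemma \ref{l2} with $\xi_v=w_v\cdot\eta_v$ and $\delta=1/24$. Put $\eta_v^\pm=\eta_v+\Delta_v^\pm w_v$. The components of the $\eta_v$ orthogonal to the $w_v$ are independent of $(\xi,\Delta^\pm)$. Hence each of $\eta^+$ and $\eta^-$ has the law of $\eta$.

We first verify (\ref{J}). Let
\[
F^\tau(\eta)=\beta^{-1}\log\int e^{\beta{\mathcal E}_Q(\omega,\eta)}\,d\kappa^{Q^\circ},
\]
where $\omega=\tau$ outside $Q^\circ$. Write $F=F^{\tau_0}$ for a fixed $\tau_0$. Let $Y_0$ be the set of $v\in Q$ such that $v+[-R,R]^2$ contains a site outside $Q^\circ$. Then $|Y_0|\le CL$. By (\ref{h2}), for all $\tau$ and $\eta$,
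\begin{equation}\label{bd}
|F^\tau(\eta)-F(\eta)|\le4C_HL+2\lambda\sum_{v\in Y_0}|\eta_v| .
\end{equation}

Condition on $\eta$, the $\zeta_I$ and the translation. Let $\omega^1,\omega^2$ be independent samples from $[\,\cdot\,]_Q^{\tau_1}$ and $[\,\cdot\,]_Q^{\tau_2}$, and write $[\,\cdot\,]$ for the average over them. Put $A'=A\cap Q^\circ$. Let $\omega^+$ equal $\omega^1$ on $A'$ and $\omega^2$ elsewhere, and let $\omega^-$ equal $\omega^2$ on $A'$ and $\omega^1$ elsewhere. Denote by ${\rm Ent}(\omega)$ the relative entropy of the law of $\omega|_{Q^\circ}$ with respect to $\kappa^{Q^\circ}$. The Gibbs variational principle gives
\begin{align*}
F^{\tau_i}(\eta)&=[{\mathcal E}_Q(\omega^i,\eta)]-\beta^{-1}{\rm Ent}(\omega^i),\qquad i=1,2,\\
F^{\tau_2}(\eta^+)&\ge[{\mathcal E}_Q(\omega^+,\eta^+)]-\beta^{-1}{\rm Ent}(\omega^+),\\
F^{\tau_1}(\eta^-)&\ge[{\mathcal E}_Q(\omega^-,\eta^-)]-\beta^{-1}{\rm Ent}(\omega^-).
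\end{align*}
Relative entropy with respect to a product measure is at least the sum of the relative entropies of two complementary marginals, with equality if these marginals are independent. Thus
\[
{\rm Ent}(\omega^+)+{\rm Ent}(\omega^-)\le{\rm Ent}(\omega^1)+{\rm Ent}(\omega^2).
\]
By (\ref{h1}), the expression
\[
H_{Q^\circ}(\omega^+)+H_{Q^\circ}(\omega^-)-H_{Q^\circ}(\omega^1)-H_{Q^\circ}(\omega^2)
\]
is unchanged when $H_{Q^\circ}$ is replaced by $H_{A'}$. By (\ref{h2}) and (\ref{per}), it is at most $2C_H|\partial A'|\le16C_HL$.

Let $Y$ consist of $Y_0$ and the sites $v\in Q$ for which $v+[-R,R]^2$ meets both $A$ and $Q\setminus A$. This exceptional set is ${\mathcal A}$-measurable, and $|Y|\le CL$. For $v\notin Y$, the pair $(f_v(\omega^+),f_v(\omega^-))$ equals $(f_v(\omega^1),f_v(\omega^2))$ if $v\in A$, and equals the reversed pair otherwise. Combining these facts, we obtain
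\begin{align*}
F^{\tau_2}(\eta^+)+F^{\tau_1}(\eta^-)\ge{}&F^{\tau_1}(\eta)+F^{\tau_2}(\eta)+\lambda(g^+,\Delta^+)+\lambda(g^-,\Delta^-)\\
&-16C_HL-2\lambda\sum_{v\in Y}(|\eta_v^+|+|\eta_v^-|).
\end{align*}
Replace the four free energies by $F$, using (\ref{bd}), and take expectations. The terms with $F$ cancel, since $\E F(\eta^\pm)=\E F(\eta)$. By (\ref{mom}), $\E(|\eta_v^\pm|\mid{\mathcal A})\le C$. Hence (\ref{J}) holds with $K=C(1+C_H/\lambda)$.

Next we estimate $\vartheta$. Partition $Q$ into blocks of side $r=8^k=L^{1/8}$, and fix a possible value $D$ of $D_I$. A block meeting both $D$ and its complement contains a boundary edge of $D$. So these blocks contain at most $r^2\per(D)$ sites in all. Put $V^\pm=\sum_{B\subset D}U_B^\pm$. By (\ref{dlr}),
\[
V^--r^2\per(D)\le\sum_{v\in D}g_v^i\le V^++r^2\per(D).
\]
Here $0\le\E(V^+-V^-)\le a_k|D|$. Since the blocks are independent, $\Var V^\pm\le r^2|D|$. Centering $\sum_{v\in D}g_v^i$ at $\E V^-$ and using Lemma \ref{l1}, we find
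\[
\vartheta\le a_k+\max_D\Big(\frac{2r}{|D|^{1/2}}+\frac{r^2\per(D)}{|D|}\Big)\le a_k+CN^{3/2}L^{-1/4}\le a_k+C/k .
\]

Inequalities (\ref{key}) and (\ref{sel}) now give
\[
a_{8k}\le a_k/8+C(1+C_H/\lambda)\,k^{-3/4}.
\]
Thus $b_k=k^{3/4}a_k$ satisfies $b_{8k}\le8^{-1/4}b_k+C(1+C_H/\lambda)$. As $b_1\le2$, the lemma follows when $k$ is a power of $8$. It extends to all $k$ by monotonicity of $a_k$.

\section{Reduction of the tour length to a sum of independent variables}

Let $X_1,X_2,\dots$ be independent and uniform in $[0,\sqrt n)^2$, and put $\X_j=\{X_1,\dots,X_j\}$. We take $T_n=T(\X_n)/\sqrt n$. Partition the square into $M=n/\ell^2$ square blocks $B$ of side $\ell\ge8^8$, where $\sqrt n/\ell$ is an integer. Set
\[
S_j=\sum_BT(\X_j\cap B),\qquad G=G(\X_n)=T(\X_n)-S_n .
\]
Let $k$ be the largest integer with $L=8^{8k}\le\ell$. As before $N=4k$, so $N$ is of order $\log\ell$. Put $\rho=N^{-1/4}$.

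We use three elementary properties of $T$. It is $2$-Lipschitz in each point. Adding $x$ to a non-empty set $\X$ increases it by an amount between $0$ and $2\,{\rm dist}(x,\X)$. For almost every configuration of at least two points, its gradient in a point $x$ is the sum of the two unit vectors pointing to $x$ from its neighbours in an optimal tour. The last property holds because $T$ is the minimum of the lengths of finitely many cyclic orders.

For $1\le p\le n$, put $\X'=\X_n\setminus\{X_p\}$ and
\[
u_p(x)\df\E\big(G(\X'\cup\{x\})-G(\X')\mid X_1,\dots,X_{p-1}\big).
\]
The $p$-th martingale difference of $G$ is $u_p(X_p)$ minus its conditional mean. Therefore
\begin{equation}\label{mart}
\Var G\le\frac1n\sum_{p=1}^n\sum_B\E\int_Bu_p^2(x)\,dx .
\end{equation}
The function $u_p$ is $4$-Lipschitz on each block. It vanishes at $X_1,\dots,X_{p-1}$, because repeating a point changes no tour length. The usual tail bound for the distance to the nearest sample point, in the whole square and within a block, gives
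\begin{equation}\label{four}
\E u_p^4(x)\le C .
\end{equation}

Fix $p$ and a block, which we write as $B=[0,\ell)^2$. Put $t=(p-1)/n$ and $u=u_p$. Let $\Phi$ be the standard normal distribution function, $\psi=\Phi'\circ\Phi^{-1}$ and $\overline\psi=\int_0^1\psi$. For $e=1,2$ and $y\in[0,\ell-\rho]^2$, define
\[
u^{(e)}(y)={\overline\psi}^{\,-1}\int_{[0,1]^2}u(y+\rho z)\,\psi(z_e)\,dz .
\]
Then $|u^{(e)}-u|\le6\rho$.

\begin{lemma}\label{l5}
For $e=1,2$,
\[
\E\int_{[0,\ell-\rho]^2}|\partial_eu^{(e)}(y)|\,dy\le\frac{C\ell^2\log N}{(1-t)\sqrt N}.
\]
\end{lemma}

\noindent{\it Proof.} Fix $y_0\in[0,\rho)^2$, and consider the small squares $c_y=y+[0,\rho)^2\subset B$ with $y\in y_0+\rho{\bf Z}^2$. Call $X_i$ mobile if $p\le i\le n$ and $X_i$ lies in one of them. Let ${\mathcal H}$ be the $\sigma$-field which records the positions of the non-mobile points and, for each mobile point, its small square and its coordinate other than the $e$-th. Given ${\mathcal H}$, the $e$-th coordinate of a mobile point $X_i\in c_y$ equals $y_e+\rho\,\Phi(\chi_i)$, where the $\chi_i$ are independent and standard normal. Write $\partial_{i,e}$ for the derivative in this coordinate, and put
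\[
b_i=\E\big(\Phi'(\chi_i)\,\partial_{i,e}G\mid{\mathcal H}\big),\qquad|b_i|\le2 .
\]
The $n(1-t)$ points $X_p,\dots,X_n$ are exchangeable and have density $1/n$. Hence
\[
\E\Big(\sum_{i\ge p:\,X_i\in c_y}b_i\ \Big|\ X_1,\dots,X_{p-1}\Big)=(1-t)\,\overline\psi\,\rho^2\,\partial_eu^{(e)}(y).
\]
Take absolute values, sum over $y$ and average over $y_0$. We see that it suffices to prove, for each $y_0$,
\begin{equation}\label{goal}
\E\sum_{X_i\text{ mobile}}|b_i|\le C\ell^2N^{-1/2}\log N .
\end{equation}

Divide $B$ into $L^2$ equal cells indexed by $v\in Q$. Their side lies between $1$ and $8^8$. Assign a mobile point of $c_y$ to the cell containing $y$, and rank the points assigned to each cell by their indices. The number $n_v$ of points assigned to $v$ satisfies $\E e^{n_v}\le C$. So the points of rank greater than $\lceil\log N\rceil$ contribute at most $C\ell^2/N$ to (\ref{goal}). Fix a rank, and let $X_{i(v)}$ be the point of this rank assigned to $v$, if there is one. It remains to show that
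\begin{equation}\label{goal2}
\E\sum_v|b_{i(v)}|\le CL^2N^{-1/2}.
\end{equation}

If $i=i(v)$ exists, let $s_v=\pm1$ be the sign of $b_i$ (with $s_v=1$ for $b_i=0$), and set
\[
\xi_v=s_v\chi_i,\qquad g_v^1=-s_v\Phi'(\chi_i)\,\partial_{i,e}T(\X_n\cap B),\qquad g_v^2=-s_v\Phi'(\chi_i)\,\partial_{i,e}T(\X_n).
\]
Otherwise let $\xi_v$ be a new independent standard normal variable and put $g_v^1=g_v^2=0$. Then $|g_v^1|,|g_v^2|\le1$, and the left side of (\ref{goal2}) equals $\E\sum_v(g^1_v-g^2_v)$. The vector $\xi$ is standard normal conditionally on ${\mathcal H}$ and the remaining $\chi_i$.

We apply Lemma \ref{l2} with $\delta=1$. Let $\X^\pm$ be the samples obtained on replacing each $\chi_{i(v)}$ by $\chi_{i(v)}+s_v\Delta_v^\pm$. Both have the law of $\X_n$. To verify (\ref{J}), we construct tours through $\X^\pm\cap B$.

Let $\T^1$ be an optimal tour of $\X_n\cap B$, and let $\T^2$ be the part inside $B$ of an optimal tour of $\X_n$. Then
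\begin{equation}\label{near}
|\T^2|\le|\T^1|+C\ell .
\end{equation}
This is clear if the tour of $\X_n$ misses $\partial B$. Otherwise, apply Lemma \ref{l3} with ${\mathcal C}=\partial B$ to the part of that tour outside $B$ together with $\T^1$, and use optimality.

Let $\widehat A$ be the union of the cells indexed by $A$, and now let ${\mathcal C}=\partial\widehat A\cup\partial B$. On the torus, the boundary of $\widehat A$ consists of two curves winding horizontally. So ${\mathcal C}$ is connected, and $|{\mathcal C}|\le C\ell$ by (\ref{per}). Cut $\T^1$ and $\T^2$ where they meet ${\mathcal C}$. Let $\T^+$ consist of the pieces of $\T^1$ inside $\widehat A$ and the pieces of $\T^2$ outside it. Let $\T^-$ consist of the other pieces. Each of these two families passes through every point of $\X_n\cap B$, and (\ref{near}) gives
\[
|\T^+|+|\T^-|\le2T(\X_n\cap B)+C\ell .
\]

Move the vertices $X_{i(v)}$ of $\T^\pm$ to their positions in $\X^\pm$, keeping all other vertices fixed. The displacement of $X_{i(v)}$ is along the $e$-th axis. It is at most $|\Delta_v^\pm|$ in modulus, and equals
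\[
\rho\,s_v\Phi'(\chi_{i(v)})\,\Delta_v^\pm+O(|\Delta_v^\pm|^{3/2}).
\]
For vectors $a\ne0$ and $b$,
\[
|a+b|-|a|-\frac{a\cdot b}{|a|}\le\min\Big\{2|b|,\frac{|b|^2}{2|a|}\Big\}\le|b|^{3/2}|a|^{-1/2}.
\]
Let $d_v$ be the minimum of $1$ and the distances from $X_{i(v)}$ to the other sample points and to the sides of the cells. Put $d_v=1$ if $i(v)$ does not exist. The segments of $\T^\pm$ at $X_{i(v)}$ have length at least $d_v$ and have the directions of the original edges.

Let $Y$ be the set of $v$ such that $v+[-1,1]^2$ meets both $A$ and $Q\setminus A$; then $|Y|\le CL$. For $v\notin Y$, the point $X_{i(v)}$ lies in $\widehat A$ exactly when $v\in A$. Its first-order contribution to the change of length is then $-\rho g_v^\pm\Delta_v^\pm$. Lemma \ref{l3} therefore gives
\[
T(\X^\pm\cap B)\le|\T^\pm|-\rho\,(g^\pm,\Delta^\pm)+C\ell+C\sum_{v\in Y}|\Delta_v^\pm|+C\sum_v|\Delta_v^\pm|^{3/2}d_v^{-1/2}.
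\]
The first sum has mean at most $CL$, by (\ref{mom}). Counting the sample points near the cell $v$, we get ${\bf P}\{d_v<x\}\le Cx$, and so $\E d_v^{-3/4}\le C$. The variables $d_v$ are independent of ${\mathcal A}$. By H\"older's inequality with exponents $3$ and $3/2$, together with (\ref{mom}) and (\ref{gam}), the second sum has mean at most $C\sum_I|D_I|^{1/4}\le CL$.

Add the two inequalities and use $\E T(\X^\pm\cap B)=\E T(\X_n\cap B)$. This yields (\ref{J}) with $K=C/\rho=CN^{1/4}$. Now (\ref{key}) implies (\ref{goal2}).\medskip

\begin{lemma}\label{l6}
We have $\Var G\le Cn\,\varepsilon^2(\ell)$.
\end{lemma}

\noindent{\it Proof.} By (\ref{four}), the indices $p$ with $\min\{t,1-t\}<1/N$ contribute at most $Cn/N$ to (\ref{mart}). Fix any other $p$ and a block $B$, and put $r=\sqrt{(\log N)/t}$. Then $1\le r\le N$. Place in $[0,\ell-1]^2$ disjoint squares $W$ of side $r$ which cover all of $B$ except for an area of at most $Cr\ell$.

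Call $W$ good if it contains one of $X_1,\dots,X_{p-1}$. A given square fails to be good with probability at most $e^{-tr^2}=1/N$. By (\ref{four}) and the Cauchy--Schwarz inequality, the integral of $u^2$ over the part of $B$ outside the good squares has mean at most $C\ell^2N^{-1/2}$.

Let $W=W_1\times W_2$ be good, so that $u(z)=0$ for some $z\in W$. Put
\[
E_W=\int_W\big(|\partial_1u^{(1)}|+|\partial_2u^{(2)}|\big).
\]
For $\rho\le a\le r$, choose an interval $I_a\subset W_2$ of length $a$ containing $z_2$. Given $x\in W$ and $y\in I_a$, follow the path from $z$ through $(z_1,y)$ and $(x_1,y)$ to $x$. Since $|u^{(e)}-u|\le6\rho$, we obtain
\[
|u(x)|\le4a+24\rho+\int_{W_1}|\partial_1u^{(1)}(h,y)|\,dh+\int_{W_2}|\partial_2u^{(2)}(x_1,h)|\,dh .
\]
Averaging over $y\in I_a$ and integrating over $x$ gives
\[
\int_W(|u|-28a)_+\le r^2E_W/a .
\]
Integrate this over $a\in[\rho,r]$. Since $|u|\le28r$ on $W$, the left side becomes $\frac1{56}\int_W(|u|-28\rho)_+^2$. Hence
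\[
\int_Wu^2\le C\rho^2r^2+Cr^2E_W\log N .
\]
Summing over the good squares and applying Lemma \ref{l5}, we get
\[
\E\int_Bu_p^2\le\frac{C\ell^2(\log N)^3}{t(1-t)\sqrt N}.
\]
Substitution in (\ref{mart}) gives $\Var G\le CnN^{-1/2}(\log N)^4$, as required.\medskip

We now Poissonize. Let $\nu$ be a Poisson variable with mean $n$, independent of the $X_i$. The sets $\X_\nu\cap B$ are then independent Poisson processes of unit intensity. Put
\[
\mu_j=\E(S_{j+1}-S_j\mid X_1,\dots,X_j),\qquad\mu=\E\mu_\nu,
\]
\[
Y_B=T(\X_\nu\cap B)-\mu\,|\X_\nu\cap B| .
\]
We have $\mu_j=M^{-1}\sum_Bq_B(\X_j\cap B)$, where $q_B(\X)\in[0,3\ell]$ is the mean increase of $T(\X)$ when a uniform point of $B$ is added. Hence $\mu$ depends only on $\ell$, and the $Y_B$ are i.i.d.\ with a law depending only on $\ell$. We remove the Poisson count by summing one-point increments, as in Kesten and Lee \cite{kl}.

\begin{lemma}\label{l7}
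With $\|\cdot\|_q$ denoting the $L_q$-norm of a random variable,
\begin{equation}\label{red}
\Big\|T_n-\E T_n-\frac1{\sqrt n}\sum_B(Y_B-\E Y_B)\Big\|_2\le C\big(\varepsilon(\ell)+\ell n^{-1/4}+\ell^3n^{-1/2}\big).
\end{equation}
\end{lemma}

\noindent{\it Proof.} Let $j$ run over $\min\{n,\nu\}\le j<\max\{n,\nu\}$, and let $\pm$ be the sign of $\nu-n$. Then
\[
S_\nu-S_n-\mu(\nu-n)=\pm\sum_j(S_{j+1}-S_j-\mu_j)\pm\sum_j(\mu_j-\mu_\nu)+(\nu-n)(\mu_\nu-\mu).
\]
Given $\nu$, the first sum consists of martingale differences bounded by $3\ell$. Its $L_2$-norm is at most $3\ell n^{1/4}$. Since $|\mu_{j+1}-\mu_j|\le3\ell/M$, the second sum has norm at most $C\ell n/M=C\ell^3$. The variable $\mu_\nu$ is an average of $M$ independent variables with values in $[0,3\ell]$. So $\|\mu_\nu-\mu\|_4\le C\ell M^{-1/2}$, and the last term has norm at most $C\ell^2$. It remains to use the identities $S_\nu-\mu\nu=\sum_BY_B$ and $\sqrt n\,T_n=S_n+G$, together with Lemma \ref{l6}.

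\section{Proof of Theorems \ref{t2} and \ref{t4}}

\noindent{\it Proof of Theorem} \ref{t2}. We may assume that $L$ exceeds any fixed absolute constant, since otherwise (\ref{main}) holds for every $\alpha_L\in[-1,1]$ once $C$ is large. Choose $k$ so that $r=8^k\le L^{1/8}<8r$. Place in $\Lambda_L$ a family of $M\ge L^{7/4}$ disjoint squares $B$ of side $r$, leaving uncovered a fraction at most $Cr/L$ of the sites. Put
\[
V^\pm=\frac1{Mr^2}\sum_BU_B^\pm,\qquad\alpha_L=\E V^- .
\]
By (\ref{dlr}), for every $\tau$,
\[
V^--Cr/L\le M_L^\tau\le V^++Cr/L .
\]
Also $0\le\E V^+-\E V^-\le a_k$. Each of $V^\pm$ is an average of $M$ independent variables with values in $[-1,1]$. Hoeffding's inequality gives
\[
{\bf P}\{|V^\pm-\E V^\pm|>L^{-1/4}\}\le2\exp\{-L^{5/4}/2\}\le e^{-L}/2 .
\]
Thus, with probability at least $1-e^{-L}$,
\[
\sup_\tau|M_L^\tau-\alpha_L|\le a_k+CL^{-1/4}.
\]
Since $k\ge c\log L$, Lemma \ref{l4} proves (\ref{main}).

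In the translation invariant case, the numbers $\E U_B^\pm/|B|$ depend only on the side $8^k$ of $B$. The upper one is non-increasing in $k$, the lower one is non-decreasing, and they differ by $a_k\to0$. Their common limit $\alpha$ satisfies $|\alpha-\alpha_L|\le a_k$. This proves the last assertion.\medskip

\noindent{\it Proof of Theorem} \ref{t4}. Put $\sigma^2(\ell)=\ell^{-2}\,\Var Y_B$. Rescaling $B$ to the unit square and conditioning on the Poisson number of its points shows that $\mu$ and $\sigma(\ell)$ are continuous in $\ell$. The normalized sum in (\ref{red}) has variance $\sigma^2(\ell)$. So the right side of (\ref{red}) also bounds $|\sqrt{\Var T_n}-\sigma(\ell)|$.

Fix $\ell\ge8^8$, and use blocks of side $\sqrt n/\lfloor\sqrt n/\ell\rfloor$. This side tends to $\ell$ as $n\to\infty$, and we get
\[
\limsup_{n\to\infty}\big|\sqrt{\Var T_n}-\sigma(\ell)\big|\le C\varepsilon(\ell).
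\]
Since $\varepsilon(\ell)\to0$ as $\ell\to\infty$, the sequence $\sqrt{\Var T_n}$ has a finite limit $\sigma$, and
\begin{equation}\label{sig}
|\sigma(\ell)-\sigma|\le C\varepsilon(\ell),\qquad\ell\ge8^8 .
\end{equation}

It suffices to treat large $n$. Take $\ell=\sqrt n/\lfloor n^{9/20}\rfloor$, which is of order $n^{1/20}$. The right sides of (\ref{red}) and (\ref{sig}) are then at most $C\varepsilon(n)$. This proves the bound for the variance.

Write $W_1$ for the least mean distance between two random variables over all their couplings. We use the following form of the mean central limit theorem (Goldstein \cite{go}). If $y_1,\dots,y_M$ are i.i.d.\ with mean zero and variance $s^2>0$, then
\[
W_1\Big(M^{-1/2}\sum_iy_i,\ sZ\Big)\le\frac{\E|y_1|^3}{s^2\sqrt M}.
\]
Apply it to the variables $(Y_B-\E Y_B)/\ell$. Their third absolute moment is at most $C\ell^6$, since $|Y_B|\le3\ell\,|\X_\nu\cap B|$. If $\sigma(\ell)\ge\varepsilon(n)$, we obtain
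\[
W_1\Big(\frac1{\sqrt n}\sum_B(Y_B-\E Y_B),\ \sigma(\ell)Z\Big)\le\frac{C\ell^7}{\varepsilon^2(n)\sqrt n}\le C\varepsilon(n).
\]
If $\sigma(\ell)<\varepsilon(n)$, the same distance is at most $2\sigma(\ell)<2\varepsilon(n)$. Together with (\ref{red}), (\ref{sig}) and the triangle inequality, this gives $W_1(T_n-\E T_n,\sigma Z)\le C\varepsilon(n)$. An optimal coupling completes the proof.

\end{document}
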